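\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\cH}{\mathcal H}
\newcommand{\fW}{\mathfrak W}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\llog}{\lesssim_{\log}}
\newcommand{\glog}{\gtrsim_{\log}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}

\title{Sharp oscillatory integral estimates on three dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dai, Gong and Guo \cite{DGG26} classified the contact order conditions for distance functions on three dimensional analytic manifolds in terms of curvature. We replace their classification by an exact rank formula for smooth metrics, and we determine the sharp $L^p$ estimate that corresponds to each contact order $k\ge5$. An elliptic H\"ormander-type operator of contact order $\le k$ satisfies the expected estimate for $p\ge(10k-8)/(3k-2)$, and this range is optimal already for distance functions. The gain over the universal exponent $10/3$ is four times the one known before.

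We also prove the conjecture in \cite{DGG26} that every three dimensional analytic manifold admits some gain over $10/3$. On every such manifold, with no curvature assumption, Kakeya sets have Hausdorff dimension at least $7/3$.
\end{abstract}

\section{Introduction}

The following conventions are in force.
\begin{enumerate}
\item We write $\bx=(x,t)\in\R^2\times\R$ and $y\in\R^2$. Manifolds are three dimensional. Phases and metrics are smooth, and analytic only when we say so.
\item Amplitudes are supported in a small neighborhood of the origin, depending on the phase. If a hypothesis holds at every point of a compact set, a partition of unity gives the conclusion on that set.
\item For a $2\times2$ matrix $S$, we denote its adjugate by $\adj S$ and its trace-free symmetric part by $S^\circ$.
\item For a function $D$ of one variable, $\|D\|_{k,t}:=\max_{0\le j\le k}|D^{(j)}(t)|$.
\end{enumerate}

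\subsection{H\"ormander-type oscillatory integrals}

A phase $\phi(\bx;y)$ is \underline{elliptic} if $\nabla_x\nabla_y\phi$ is invertible and the surfaces $y\mapsto\nabla_\bx\phi(\bx;y)$ have definite second fundamental form. For such a phase, put
\[
\mathcal T_Nf(\bx):=\int_{\R^2}e^{iN\phi(\bx;y)}a(\bx;y)f(y)\,dy .
\]
H\"ormander's problem \cite{Hor73} asks for which $p$ one has
\begin{equation}\label{goal}
\|\mathcal T_Nf\|_{L^p(\R^3)}\lesssim_{\varepsilon}N^{-3/p+\varepsilon}\|f\|_{L^p(\R^2)}\qquad(N\ge1,\ \varepsilon>0).
\end{equation}
The range $p\ge10/3$ is valid for all elliptic phases, and no larger range is; see \cite{Lee06,BG11,GHI19,MS97}.

The \underline{characteristic curves} are the graphs $x=X(t)$ defined by
\begin{equation}\label{char}
\nabla_y\phi(X(t),t;y)=w .
\end{equation}
They have four parameters $(w,y)$. A $\phi$-Kakeya set contains, for every small $y$, a curve \eqref{char} that passes close to the origin, with $t$ running over a fixed interval about $0$. Along the curve through the origin with $y=0$, set
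\[
W(t):=\nabla_y^2\phi(X(t),t;0)-\nabla_y^2\phi(0,0;0).
\]
Let $\fW_k$ be the $4\times k$ matrix whose $j$-th column is the $j$-th derivative of $(\det W,W_{11},W_{12},W_{22})$ at $t=0$. The phase has \underline{contact order $\le k$} if $\rank\fW_k=4$.

Under this condition, Dai, Gong, Guo and Zhang \cite{DGGZ24} proved \eqref{goal} for
\begin{equation}\label{old}
p\ge\frac{10}3-\frac1{9k-6},
\end{equation}
and $\phi$-Kakeya sets are known to have dimension at least $2+\frac1{2k-1}$ \cite{GLX25,DGG26}. Non-explicit gains are available under weaker conditions. For \eqref{goal}, they were obtained for translation-invariant analytic phases in \cite{CGG25,BHR26}. For Kakeya sets, they were obtained for semi-algebraic families of curves in \cite{GGNSZ26}.

We shall need a condition that allows the rank of $\fW_k$ to change from curve to curve. Let $\zeta_1,\zeta_2$ be tangent vectors to the parameter space at some curve. Write
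\begin{equation}\label{defD}
J_i(t):=\partial_{\zeta_i}X(t),\qquad D(t):=\det(J_1(t),J_2(t)).
\end{equation}

\begin{definition}
Let $k\ge2$. The phase $\phi$ is \underline{non-compressing of order $\le k$} if
\begin{equation}\label{nc}
\|D\|_{k,t}\gtrsim|\det(dy(\zeta_1),dy(\zeta_2))|
\end{equation}
uniformly in $\zeta_1,\zeta_2$, for small $t$ and for all curves close to the central one.
\end{definition}

\subsection{Carleson-Sj\"olin operators and curvature}

Let $\gamma$ be a unit speed geodesic on a manifold $\mathcal M$. Choose coordinates in which $\gamma(t)=(0,0,t)$, analytic ones if $\mathcal M$ is analytic. Let $\epsilon>0$ be smaller than the injectivity radius at $\gamma(0)$. The reduced Carleson-Sj\"olin operator is $\mathcal T_N$ with the phase
\[
\dist_\epsilon(\bx;y):=\dist(\bx,(y,\epsilon)).
\]
This phase is elliptic, and its characteristic curves with parameter $y$ are the geodesics through $(y,\epsilon)$; see \cite{DGGZ24}. Its Kakeya sets are called Kakeya sets on $\mathcal M$.

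Let $R(t)$ be the matrix of the Jacobi operator along $\gamma$ in a parallel orthonormal frame of $\dot\gamma^\perp$. Thus normal Jacobi fields solve $J''=-RJ$. The \underline{chaotic curvature condition of order $\le j$} was introduced by Sogge \cite{Sog99} for $j=1$ and by Dai, Gong and Guo for general $j$. By \cite[Theorem 2.2]{DGG26}, it holds at $\gamma(0)$ along $\gamma$ exactly when $R(0),\dots,R^{(j)}(0)$ are not simultaneously diagonalizable. We take this as the definition. Equivalently, the trace-free parts of these matrices span a plane.

\section{Statement of main results}

Our first theorem is geometric.

\begin{theorem}\label{geom}
Let $\phi=\dist_\epsilon$.
\begin{enumerate}
\item[(1)] For every smooth metric, every $\epsilon$ as above and every $k\ge2$,
\[
\rank\fW_k=2+\dim\operatorname{span}\{(R^\circ)^{(j)}(0):0\le j\le k-3\}.
\]
\item[(2)] If the metric is analytic, then $\phi$ is non-compressing of some finite order.
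\end{enumerate}
\end{theorem}

The three cases of the classification in \cite[Theorem 2.2]{DGG26} correspond to the values $0,1,2$ of the dimension in Item (1). That theorem concerns analytic metrics and small $\epsilon$. The formula shows that the rank never depends on $\epsilon$. Item (2) gives a bound that stays uniform near geodesics where the rank drops.

Our second theorem finds the exponent that belongs to each contact order. Set
\[
p_k:=\frac{10k-8}{3k-2}=\frac{10}3-\frac4{9k-6}.
\]

\begin{theorem}\label{main}
\begin{enumerate}
\item[(1)] Let $k\ge5$. If $\phi$ is elliptic and has contact order $\le k$, then \eqref{goal} holds for all $p\ge p_k$.
\item[(2)] For every $k\ge4$ there is an analytic metric such that $\dist_\epsilon$ has contact order $\le k$ and \eqref{goal} fails for all $p<p_k$, whenever $a(0;0)\ne0$.
\item[(3)] If $\phi$ is elliptic and non-compressing of order $\le k$, then \eqref{goal} holds for all $p\ge p_{2k+6}$, and every $\phi$-Kakeya set has Hausdorff dimension at least $7/3$.
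\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor1}
Let $k\ge5$, and let $\mathcal M$ have chaotic curvature of order $\le k-3$ at $\gamma(0)$ along $\gamma$. Then the reduced Carleson-Sj\"olin operator satisfies \eqref{goal} for $p\ge p_k$. No smaller exponent is possible under this hypothesis.
\end{corollary}

\begin{corollary}\label{cor2}
On every analytic manifold, the reduced Carleson-Sj\"olin operator satisfies \eqref{goal} for $p\ge10/3-\kappa$ with some $\kappa>0$, and Kakeya sets have Hausdorff dimension at least $7/3$.
\end{corollary}

The first assertion of Corollary \ref{cor2} is the conjecture that closes Section 2 of \cite{DGG26}. The consequence anticipated there for Kakeya sets is a bound $2+\kappa'$ with $\kappa'$ depending on the manifold, and the bound proved there for generic manifolds is $2+1/11$.

The table compares the exponents. By \cite[Theorem 2.7]{DGG26}, a generic metric has chaotic curvature of order $\le3$ near a given point, so the column $k=6$ applies to it.

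\begin{center}
\begin{tabular}{|l|c|c|c|c|}
\hline
 & $k=4$ & $k=5$ & $k=6$ & any analytic metric\\ \hline
previous exponent & $33/10$ & $43/13$ & $53/16$ & $10/3$\\ \hline
Theorem \ref{main} & $42/13$ & $42/13$ (sharp) & $13/4$ (sharp) & $<10/3$\\ \hline
\end{tabular}
\end{center}

Let us state what is not proved. For $k=4$ we only place the optimal exponent between $16/5$ and $42/13$. (By \cite[Theorem 2.7]{DGG26}, no manifold has $k=4$ in all directions.) Sharpness always refers to the class of operators satisfying the stated local hypothesis, and individual operators may do better. We do not claim that $7/3$ is optimal. Sogge \cite{Sog99} obtained this number for Nikodym-type sets under chaotic curvature of order $\le1$. Larger bounds are known in special cases, such as constant curvature and the open class of translation-invariant phases of Nadjimzadah \cite{Nad25}.

\medskip

The bound \eqref{old} comes from polynomial partitioning. We use instead the method of Wang and Wu \cite{WW24}, which combines refined decoupling with a two-ends incidence estimate; it was applied to H\"ormander-type operators in \cite{BHR26}. The main new ingredient is Proposition \ref{inc}, an incidence estimate for curved tubes that holds uniformly on small cubes, where curvature is weak.

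Its proof builds on the arguments of C\'ordoba \cite{Cor77}, Bourgain \cite{Bou91} and Wolff \cite{Wol95}, and on the high-low method of Guth, Solomon and Wang \cite{GSW19}. The idea of studying the curves that meet two given curves appears in \cite{Sog99} and in an argument of Katz recorded in \cite{Wis05}. The examples in Item (2) adapt those of Minicozzi and Sogge \cite{MS97}.

\section{Proof of corollaries}

By Theorem \ref{geom}(1), the hypothesis of Corollary \ref{cor1} is equivalent to $\rank\fW_k=4$. That corollary therefore follows from Items (1) and (2) of Theorem \ref{main}. Corollary \ref{cor2} follows from Theorem \ref{geom}(2) and Theorem \ref{main}(3).

\section{Proof of Theorem \ref{geom}}

\subsection{Preliminary calculations}

\begin{lemma}\label{jets}
Let $\phi$ be elliptic. Along the central curve, the $k$-jets at $0$ of the functions \eqref{defD} span a space of dimension $1+\rank\fW_k$. If $\rank\fW_k=4$, then
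\begin{equation}\label{full}
\|D\|_{k,t}\gtrsim|\zeta_1\wedge\zeta_2|
\end{equation}
for small $t$ and all nearby curves. In particular, $\phi$ is then non-compressing of order $\le k$.
\end{lemma}

\begin{proof}
Differentiating \eqref{char} gives $D=g\det(Q-WP)$. Here $g=(\det\nabla_x\nabla_y\phi)^{-1}$ does not vanish, and the constant matrices $P,Q$ have the columns $dy(\zeta_i)$ and $dw(\zeta_i)-\nabla^2_y\phi(0;0)\,dy(\zeta_i)$. We have
\[
\det(Q-WP)=\det Q-\tr(WP\adj Q)+\det P\det W .
\]
As $P,Q$ vary, these functions have the same span as $1,W_{11},W_{12},W_{22},\det W$. Since $W(0)=0$, the first assertion follows.

Suppose that $\rank\fW_k=4$ and $\|D\|_{k,0}=0$. Then $\det P=\det Q=0$ and $P\adj Q$ is skew-symmetric. A singular skew-symmetric $2\times2$ matrix is zero. So all six Pl\"ucker coordinates of $\zeta_1\wedge\zeta_2$ vanish. Now \eqref{full} follows from continuity and the compactness of the Grassmannian.
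\end{proof}

\subsection{Proof of the first item}

Modulo $\dot\gamma$, the variations $J_i$ are arbitrary normal Jacobi fields. Hence $D$ is a fixed non-vanishing smooth multiple of $\mathcal D:=\det\mathbf J$, where $\mathbf J$ is an arbitrary $2\times2$ solution of $\mathbf J''=-R\mathbf J$. Put
\[
S:=\mathbf J'\adj\mathbf J,\qquad F:=\det\mathbf J',\qquad \varkappa:=\tfrac12\tr R .
\]
Using $\mathbf J\adj\mathbf J'=\mathcal D'I-S$, we find
\[
\mathcal D'=\tr S,\qquad S'=FI-\mathcal DR,\qquad F'=-\varkappa\mathcal D'+\tr(R^\circ S^\circ).
\]
Thus $\mathcal D''=2F-2\varkappa\mathcal D$, and
\begin{equation}\label{ode}
\mathcal D'''+4\varkappa\mathcal D'+2\varkappa'\mathcal D=2\tr(R^\circ S^\circ),\qquad (S^\circ)'=-\mathcal DR^\circ .
\end{equation}
The entries of $(\mathcal D,S,F)(0)$ are the six Pl\"ucker coordinates of the initial data of $\mathbf J$. So linear combinations of the pairs $(\mathcal D,S^\circ)$ fill the five dimensional solution space of \eqref{ode}.

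If a solution has $\mathcal D=O(t^{k+1})$, then $S^\circ=S^\circ(0)+O(t^{k+2})$, and the first equation gives
\begin{equation}\label{ker}
\mathcal D(0)=\mathcal D'(0)=\mathcal D''(0)=0,\qquad \tr(R^\circ(t)S^\circ(0))=O(t^{k-2}).
\end{equation}
Conversely, assume \eqref{ker}. If $\mathcal D=O(t^j)$ with $3\le j\le k$, then \eqref{ode} gives $\mathcal D'''=O(t^{j-2})$, and so $\mathcal D=O(t^{j+1})$. By induction $\mathcal D=O(t^{k+1})$.

Let $d$ be the dimension in Item (1). The solutions satisfying \eqref{ker} form a space of dimension $2-d$. Hence the $k$-jets of $\mathcal D$ span a space of dimension $3+d$, and Lemma \ref{jets} gives the formula.

\subsection{Proof of the second item}

We use a Noetherian argument in the manner of Bautin; compare \cite{FY97}. It suffices to prove \eqref{nc} for orthonormal $\zeta_1,\zeta_2$. For $\omega=(\bx,y,\zeta_1,\zeta_2)$, let $c:[0,1]\to\mathcal M$ be the geodesic from $\bx=(x,t)$ to $(y,\epsilon)$. Let $\tilde J_i$ be the normal Jacobi field along $c$ given by $\zeta_i$, and put
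\[
\Phi(s,\omega):=\operatorname{vol}(\tilde J_1(s),\tilde J_2(s),\dot c(s)).
\]
This function is analytic. Modulo $\dot c$, we have $\tilde J_i(1)=(dy(\zeta_i),0)$. Therefore
\[
|\Phi(1,\omega)|\sim|\det(dy(\zeta_1),dy(\zeta_2))|,\qquad \max_{j\le k}|\partial_s^j\Phi(0,\omega)|\sim_k\|D\|_{k,t}.
\]

Fix $\omega_0$, and let $(\mathcal O,\mathfrak m)$ be the local ring of analytic germs at $\omega_0$. It is Noetherian. So the ideal $\mathcal I$ generated by all the germs $\partial_s^j\Phi(0,\cdot)$ is generated by those with $j\le k$, for some $k$. For each $l$, the class of $\Phi(s,\cdot)$ in the finite dimensional space $\mathcal O/(\mathcal I+\mathfrak m^l)$ is analytic in $s\in[0,1]$. It vanishes to infinite order at $s=0$, and hence it vanishes at $s=1$. By Krull's intersection theorem, $\Phi(1,\cdot)\in\mathcal I$. Consequently
\[
|\Phi(1,\omega)|\lesssim\max_{j\le k}|\partial_s^j\Phi(0,\omega)|
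\]
near $\omega_0$. Compactness finishes the proof.

\section{Proof of Theorem \ref{main}: The incidence estimate}

\subsection{Model families}\label{model}

Take a cube with center $(x_0,t_0)$ and side $\lambda$, and rescale it to unit size. The curve with parameter $y$ through $(x_0+\lambda u,t_0)$ becomes the graph of
\begin{equation}\label{X}
X(t;z)=u+tv+\lambda G(t;z),\qquad z=(u,v)\in\R^2\times\R^2 .
\end{equation}
Here $v$ is the velocity at $(x_0,t_0)$ of the curve with parameter $y$ through that point. By ellipticity, $y\mapsto v$ is a local diffeomorphism. All derivatives of $G$ are bounded independently of the cube.

Define $D$ for \eqref{X} as in \eqref{defD}. It is $\lambda^{-2}$ times the original $D$, evaluated at $t_0+\lambda t$. So \eqref{nc} implies
\begin{equation}\tag{N}
\|D\|_{k,t}\gtrsim\lambda^{k-2}|\det(dv(\zeta_1),dv(\zeta_2))|,
\end{equation}
and \eqref{full} implies
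\begin{equation}\tag{C}
\|D\|_{k,t}\gtrsim\lambda^{k-1}|\zeta_1\wedge\zeta_2| .
\end{equation}
Indeed, scaling gives (C) for the five Pl\"ucker coordinates other than $\det(du(\zeta_1),du(\zeta_2))$. The sixth is controlled by these five and $|D(t)|$, because its coefficient in $D(t)$ is $1+O(\lambda)$.

A \underline{model family} is any family \eqref{X} defined for $|t|\le2$ and $z\in[-1,2]^4$, with fixed bounds on the derivatives of $G$ and with $\lambda$ sufficiently small. The form \eqref{X}, the value of $\lambda$ and the conditions (N), (C) are preserved under
\begin{equation}\label{resc}
X(t;z)\longmapsto\theta^{-1}\big(X(t;z_0+\theta z)-X(t;z_0)\big),\qquad 0<\theta\le1 .
\end{equation}
In particular, the characteristic curves that meet a small cube can be divided among $O(1)$ model families, with parameters in $[0,1)^4$.

Fix $\alpha\in(0,1)$ and $A\ge1$. Let $K$ be large and $K^{-A}\le\delta,\sigma\le1$. We write $\llog$ for an inequality up to a power of $\log K$. We write $\la$ for an inequality up to $CK^{C_0}$, where $C_0$ depends only on $k$, while $C$ may also depend on $\alpha$, $A$ and the fixed bounds.

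A \underline{tube} $T$ is a parameter $z_T=(u_T,v_T)\in[0,1)^4$, with curve $X_T$. We consider $M$ tubes whose directions $v_T$ are $\delta$-separated, so that $M\lesssim\delta^{-2}$. Each tube has a measurable \underline{shading} $Y(T)\subset[-1,1]$ satisfying the two-ends condition
\begin{equation}\label{ends}
|Y(T)\cap I|\lesssim K^{-\alpha}\sigma\quad\text{for all intervals $I$ of length }1/K .
\end{equation}
A \underline{cell} is a pair $(q,t)$, where $q$ is a square of a $\delta$-grid in $\R^2$; the grid may be translated continuously with $t$. Cells are measured by counting measure times $dt$. The tube $T$ is \underline{shaded at} $(q,t)$ if $t\in Y(T)$ and $X_T(t)\in q$. Let $E$ be the set of cells at which some tube is shaded.

\begin{proposition}\label{inc}
Assume that $|Y(T)|\sim\sigma$ for every $T$, and put $\mu:=\sigma M/|E|$.
\begin{enumerate}
\item[(1)] If {\rm(C)} holds and $k\ge5$, then $(\mu\delta)^{k-1}\la\delta\sigma^{-k/2}$.
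\item[(2)] If {\rm(N)} holds, then $(\mu\delta)^{3}\la\delta\lambda^{2-k}\sigma^{-5}$ and $(\mu\delta)^{2k+5}\la\delta\sigma^{-k-3}$.
\end{enumerate}
\end{proposition}

The rest of this section proves the proposition.

\subsection{Preliminary reductions}

For two tubes, put $d=d(T,T'):=\max(\delta,|z_T-z_{T'}|)$, and write $\Delta$ for differences between them. By \eqref{X},
\begin{equation}\label{affine}
\Delta X(t)=\Delta u+t\Delta v+O(\lambda|\Delta z|),
\end{equation}
and the derivatives of the error obey the same bound. It follows that
\begin{equation}\label{two}
|\Delta z|\lesssim|\Delta v|+|\Delta X(t)|,\qquad |t-t'|\,|\Delta z|\lesssim|\Delta X(t)|+|\Delta X(t')| .
\end{equation}
In particular, two tubes are within distance $\rho\ge\delta$ of each other for a time $O(\rho/d)$.

Let $\beta=3/4$ in Item (1) and $\beta=2/3$ in Item (2). Call a configuration \underline{regular}, with multiplicity $\mu$, if:
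\begin{enumerate}
\item[(R1)] \eqref{ends} holds, $|Y(T)|\lesssim\sigma$ for all $T$, and $\sum_T|Y(T)|\glog\sigma M$;
\item[(R2)] at each cell of $E$ there are $\sim_{\log}\mu$ shaded tubes, and $\llog r^\beta\mu$ of them lie in any ball of radius $r\ge\delta$ in parameter space.
\end{enumerate}
In that case $\mu|E|\sim_{\log}\sigma M$.

It suffices to treat regular configurations. To see this, discard the cells with less than half the average multiplicity. At each other cell, choose a dyadic cube $B\subset[0,1)^4$, of side $\theta\ge\delta$, that maximizes $\theta^{-\beta}$ times the number of shaded tubes in $B$. Remove this cluster of tubes, and repeat until half of the tubes at the cell have been removed. Each cluster has $\gtrsim\theta^\beta\mu$ members, and a ball of radius $r\theta\ge\delta$ contains a fraction $O(r^\beta)$ of them.

Pigeonhole $\theta$ and the size $\mu'$ of the clusters. For some cube $B$ of side $\theta$, the retained clusters belonging to $B$ carry a fraction $\glog1$ of the total shading of the tubes in $B$. After \eqref{resc}, they form a regular configuration at scale $\delta/\theta$ with multiplicity $\mu'\gtrsim\theta^\beta\mu$. Each bound in Proposition \ref{inc} has the form $\mu\la\delta^{-b}F(\sigma,\lambda)$ with $b\ge\beta$. So the bound for $\mu'$ implies the bound for $\mu$.

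From now on the configuration is regular. We may assume that $\delta\le K^{-100}$, as otherwise the bounds are trivial. If $\lambda<\delta$, we increase $\lambda$ to $\delta$ and rescale $G$. This may destroy (N) and (C), but the case $\lambda=\delta$ will be settled without them.

We record the bush estimate. By \eqref{ends}, a tube with $|Y(T)|\glog\sigma$ is shaded at a set of measure $\glog\sigma^2$ of pairs of cells whose times differ by at least $1/K$. By \eqref{two}, such a pair belongs to $\la1$ tubes. Hence $\sigma^2M\la|E|^2$, that is,
\begin{equation}\label{bush}
\sigma M/|E|\la M^{1/2}.
\end{equation}
This argument uses only (R1). Put
\[
m:=\mu\delta,\qquad h:=\frac{\mu^2\sigma}{\delta M}\gtrsim\frac{m^2\sigma}{\delta}.
\]
By \eqref{bush}, $m\la1$. Consequently all the bounds in Proposition \ref{inc} follow if
\begin{equation}\label{done}
h\la1/\sigma,
\end{equation}
since then $m^2\la\delta\sigma^{-2}$.

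\subsection{Hairbrushes}

A \underline{hairbrush} consists of a tube $T_0$, a $K^2\delta$-separated set of $\ga\sigma/\delta$ times in $Y(T_0)$, called feet, and $\sim_{\log}\mu$ bristles for each foot. A bristle $T$ with foot $t_T$ is a tube shaded at the same cell as $T_0$ at time $t_T$, such that
\[
|v_T-v_{T_0}|\ge1/K,\qquad |Y(T)|\glog\sigma .
\]
By \eqref{two}, a bristle has only one foot. So the set $\cH$ of bristles satisfies
\begin{equation}\label{size}
\#\cH\ga\mu\sigma/\delta,\qquad \sigma\#\cH/|E|\ga h .
\end{equation}
Let $e_T$ be the unit vector along $v_T-v_{T_0}$, taken up to sign.

A \underline{crossing} is a cell together with an ordered pair $(T_0,T)$ of tubes shaded there. Every set of crossings of measure $\glog\mu^2|E|$ contains a hairbrush. Indeed, by (R2) we may discard the crossings with $|v_T-v_{T_0}|<1/K$, and those with $|Y(T)|\le\sigma(\log K)^{-C}$ for a large $C$. Some $T_0$ then has $\glog\mu$ partners at each time in a set of measure $\glog\sigma$. Take a maximal separated subset of these times.

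Say that two tubes \underline{meet} at time $s$ if they are within $2\delta$ of each other at that time. For a unit vector $n\in\R^2$, write $n\cdot z:=(n\cdot u,n\cdot v)$.

\begin{lemma}\label{meet}
Suppose that $T,T'$ meet a tube $S$ at times $s,s'$, and let $d=d(T,T')$. Then $|s-s'|\,|v_T-v_S|\lesssim d$. If also
\[
|n\cdot(v_T-v_S)|\le b(\delta+\lambda|v_T-v_S|)
\]
with $b\ge1$, then $|n\cdot(X_T-X_{T'})(s')|\lesssim b(\delta+\lambda d)$.
\end{lemma}

\begin{proof}
Put $\xi=v_T-v_S$. By \eqref{affine} and \eqref{two},
\[
(X_T-X_{T'})(s')=(X_T-X_S)(s')+O(\delta)=(s'-s)\big(\xi+O(\lambda|\xi|)\big)+O(\delta).
\]
The left side is $O(d)$, which gives the first claim. Taking the inner product with $n$ gives the second.
\end{proof}

For two bristles, Lemma \ref{meet} gives
\begin{equation}\label{feet}
|t_T-t_{T'}|\lesssim Kd .
\end{equation}
Suppose in addition that $|n\cdot e_T|\le\lambda$, and that $|n\cdot\Delta X(t)|\lesssim\delta$ at a time with $|t-t_{T'}|\ge1/(2K)$. Then $n\cdot\Delta X=O(\delta+\lambda d)$ at both $t$ and $t_{T'}$. So \eqref{affine} yields
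\begin{equation}\label{cone}
|n\cdot\Delta z|\lesssim K(\delta+\lambda d).
\end{equation}
When this applies with $n\perp e_T$, the angle between $e_T$ and $e_{T'}$ is $O(K^2\lambda)$.

\begin{lemma}\label{clean}
After shrinking the shadings of the bristles and discarding at most half of the bristles, the following hold for all dyadic $r\in[\delta,4]$.
\begin{enumerate}
\item[(a)] Each bristle has $|Y(T)|\glog\sigma$, and $|t-t_T|\ge1/K$ on $Y(T)$.
\item[(b)] At each cell, a ball of radius $r$ contains $\la\lambda r/\delta+1/\sigma$ shaded bristles.
\item[(c)] Let $E_r(T_1)$ be the set of cells at which some bristle $T$ with $d(T,T_1)\le r$ is shaded. Then
\[
\sum_{T_1\in\cH}|E_r(T_1)|\la\min(r^\beta,r\sigma^{-2})\,|E|\,\#\cH .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
First delete the times with $|t-t_T|<1/K$. Each further deletion below removes total measure at most $\sigma\#\cH/K$ for each $r$. By \eqref{ends}, most bristles keep half of their shading, which gives (a).

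\emph{Proof of (c).} If $(q,t)\in E_r(T_1)$, then $X_{T_1}(t)$ is within $O(r)$ of $q$. We bound the number of such $T_1$ for a given cell in two ways.

Suppose that $r\le K^{-3}$. By \eqref{feet}, $|t-t_{T_1}|\ge1/(2K)$. By \eqref{two}, the bristles $T_1$ with a given foot lie in a ball of radius $O(Kr)$. So (R2) bounds their total number by $\la r^\beta\#\cH$. For $r>K^{-3}$ this bound is trivial.

Next, \eqref{two}, \eqref{feet} and \eqref{size} give, for each bristle $T$,
\[
\sum_{T_1\in\cH}\big|\{t:|X_T(t)-X_{T_1}(t)|\lesssim r\}\big|\llog\mu\sum_{\text{feet }s}\min\Big(1,\frac{Kr}{|s-t_T|}\Big)\la\frac{\mu r}{\delta}\la\frac r\sigma\,\#\cH .
\]
After deleting measure $\sigma/K$ from $Y(T)$, only $\la r\sigma^{-2}\#\cH$ bristles pass within $O(r)$ of any shaded point of $T$. This is the second bound.

\emph{Proof of (b).} Suppose first that $\lambda\ge K^{-3}$. By \eqref{feet}, the bristles in question have $\la r/\delta$ feet. By \eqref{two}, there are $\la1$ of them for each foot. This suffices.

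Now let $\lambda<K^{-3}$ and put $\rho:=\delta/(K^3\lambda)\ge\delta$. Sort the bristles into groups, according to the dyadic $r$-cube containing $z_T$ and the arc of length $\lambda$ containing $e_T$. By \eqref{cone}, the bristles shaded at one cell use $O(K^2)$ arcs. So it is enough to treat one group $\mathcal G$. Rotate coordinates so that its arc contains $(1,0)$.

Let $g=\psi(\cdot/\delta)$, where $\psi\ge0$ is a bump function equal to $1$ on $[-2,2]$. Let $\chi_T\ge0$ be a cutoff, smooth at scale $1/K$, that equals $1$ on $Y(T)$ and is supported in $\{|t|<2,\ |t-t_T|>1/(2K)\}$. The function
\[
F(x,t):=\sum_{T\in\mathcal G}\chi_T(t)\,g(x_1-X_{T,1}(t))\,g(x_2-X_{T,2}(t))
\]
dominates, on each cell, the number of members of $\mathcal G$ shaded there.

Take $\varphi\in C_c^\infty(\R)$ with integral $1$ and with vanishing moments of orders $1,\dots,L$, where $L$ is large in terms of $A$. Put $\varphi_\rho=\rho^{-1}\varphi(\cdot/\rho)$. Split the first factor $g$ into $g*\varphi_\rho$ and $g-g*\varphi_\rho$, and write $F=F_{\rm lo}+F_{\rm hi}$ accordingly. If the supports of the terms belonging to $T$ and $T'$ intersect, then \eqref{cone} and \eqref{two} give
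\begin{equation}\label{ov}
|\Delta v_2|\lesssim K(\delta+\lambda d),\qquad d\lesssim|\Delta v|+\rho .
\end{equation}
In particular, $|\Delta v_2|\lesssim K\delta+|\Delta v_1|$. Since directions are separated, $O(Kr/\delta)$ terms contribute to $F_{\rm lo}$ at any point. Each is $O(\delta/\rho)$. Therefore
\[
\|F_{\rm lo}\|_\infty\la\lambda r/\delta .
\]

The inner product of two terms of $F_{\rm hi}$ has the form
\begin{equation}\label{corr}
\delta^2\int\chi_T(t)\chi_{T'}(t)\,a_1(\Delta X_1(t))\,a_2(\Delta X_2(t)/\delta)\,dt .
\end{equation}
Here $a_2$ is a fixed bump function, the moments of $a_1$ of orders $0,\dots,L$ vanish, and
\[
|a_1(x)|\lesssim\mathbf 1_{|x|\lesssim\delta}+(\delta/\rho)\mathbf 1_{|x|\lesssim\rho}.
\]
By \eqref{two}, the integral in \eqref{corr} is $O(\delta/d)$. If $d\le\delta/\lambda$, then by \eqref{ov} each $T$ has $O(Kd/\delta)$ partners at distance $\sim d$. These pairs contribute $\la\delta^2\#\mathcal G$ in total.

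If $d>\delta/\lambda$, then \eqref{ov} and \eqref{affine} show that $|\Delta X_1'|\sim d$. All derivatives of $\Delta X_1$ are $O(d)$, and all derivatives of positive order of $\Delta X_2$ are $O(K\lambda d)$. Use $x=\Delta X_1(t)$ as the variable of integration. The function multiplying $a_1(x)$ has $L$-th derivative $O(d^{-1}(K\lambda/\delta)^L)$. By the vanishing moments, the integral is $O((K\lambda\rho/\delta)^L)=O(K^{-2L})$, which is negligible. We conclude that
\[
\|F_{\rm hi}\|_2^2\la\delta^2\#\mathcal G .
\]

Consider the cells where the multiplicity of $\mathcal G$ exceeds $2\|F_{\rm lo}\|_\infty+K^C/\sigma$. On these cells $F_{\rm hi}$ is at least half the multiplicity. For a large absolute constant $C$, they therefore carry total shading at most $\sigma\#\mathcal G/K$. Deleting this shading proves (b).
\end{proof}

By Cauchy-Schwarz and \eqref{size}, the square of the multiplicity of $\cH$ has integral $\ga h\sigma\#\cH$. Choose a dyadic $r$ such that the pairs with $r/2<d\le r$ contribute $\ga h\sigma\#\cH$. For $T_1\in\cH$, let
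\[
P(T_1):=\{T\in\cH:\ r/2<d(T,T_1)\le r,\ \ T\text{ and }T_1\text{ are shaded at a common cell}\}.
\]
Lemma \ref{clean}(b), and the fact that each pair contributes $O(\delta/r)$, give respectively
\begin{equation}\label{H}
h\la\frac{\lambda r}\delta+\frac1\sigma,\qquad\quad \sum_{T_1\in\cH}\#P(T_1)\ga\frac{h\sigma r}\delta\,\#\cH .
\end{equation}
If $\lambda r/\delta\le K^3/\sigma$, then \eqref{done} holds. This covers the case $\lambda=\delta$. For any hairbrush that we use, we may therefore assume
\begin{equation}\label{r}
r\ge K^3\delta,\qquad h\la\lambda r/\delta .
\end{equation}

An \underline{$r$-plank} with orientation $e$ is a set of tubes of diameter at most $2r$ in which every pair satisfies
\[
|e^\perp\cdot\Delta z|\le K^4(\delta+\lambda d).
\]
We claim that $P(T_1)$ is an $r$-plank with orientation $e_{T_1}$. Let $n\perp e_{T_1}$ and $T,T'\in P(T_1)$. Apply \eqref{cone} to the pair $T_1,T$. It shows that Lemma \ref{meet} applies with $b=O(K^2)$, both for $S=T_1$ and for $S=T_0$. Thus $n\cdot(X_T-X_{T'})=O(K^2(\delta+\lambda d))$ at the foot of $T'$ and at a shaded time where $T'$ meets $T_1$. These times differ by at least $1/K$, and \eqref{affine} proves the claim.

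\subsection{Curves meeting two given curves}

This is the only step that uses (N) or (C). We need two estimates of a type familiar from Yomdin's work; see \cite{YC04}, also for the facts about semi-algebraic sets used in the proof.

\begin{lemma}\label{tame}
Let $z=(u,v):\Omega\to\R^4$ and $\Psi:\Omega\to\R^2$ be polynomial maps of bounded degree on a square $\Omega$, and let $\rho\ge\delta$.
\begin{enumerate}
\item[(a)] Let $Z$ be the set where $\Psi$ lies in a given disc of radius $\rho$ and $|d\Psi(\xi)|\ge\eta|dz(\xi)|$ for all $\xi$. Then $z(Z)$ is covered by $O(1)$ balls of radius $\rho/\eta$.
\item[(b)] Let $Z$ be the set where $z$ lies in a given ball of radius $\rho$ and $|\det dv|\le\kappa|\partial_1z\wedge\partial_2z|$. Then $v(Z)$ meets $O(\rho/\delta+\kappa\rho^2/\delta^2)$ squares of a $\delta$-grid.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $Z$ is semi-algebraic of bounded complexity.

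In (a), $Z$ has $O(1)$ components, and two points of one component are joined in $Z$ by a semi-algebraic path of bounded complexity. The path splits into $O(1)$ arcs on which both coordinates of $\Psi$ are monotone. Its image under $\Psi$ thus has length $O(\rho)$, counted with multiplicity. So its image under $z$ has length $O(\rho/\eta)$.

In (b), apply the area formula and B\'ezout's theorem to the six coordinate projections of $z$. This gives $\int_Z|\partial_1z\wedge\partial_2z|\lesssim\rho^2$. Hence $v(Z)$ has area $O(\kappa\rho^2)$. Its boundary lies in an algebraic curve of bounded degree, and so meets $O(\rho/\delta)$ squares.
\end{proof}

\begin{lemma}\label{tau}
For every $T_1\in\cH$ we have $\sigma\#P(T_1)\la\tau|E_r(T_1)|$, where
\[
\tau:=\min(\lambda^{2-k}+\sigma^{-1},\ \lambda^{3/2-k})\ \text{ under {\rm(C)}},\qquad \tau:=\lambda^{2-k}\sigma^{-1}\ \text{ under {\rm(N)}}.
\]
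\end{lemma}

\begin{proof}
Write $P=P(T_1)$. For $s=(s_0,s_1)$, let $z(s)$ be the parameter of the curve that agrees with $X_{T_0}$ at time $s_0$ and with $X_{T_1}$ at time $s_1$. The map
\[
z\longmapsto\Big(X(s_0;z),\ \frac{X(s_1;z)-X(s_0;z)}{s_1-s_0}\Big)
\]
is a smooth $O(\lambda)$ perturbation of $z\mapsto(u+s_0v,v)$. Hence each $T\in P$ has a point $s_T$ with
\[
|s_0-s_1|\ge1/K,\qquad |z(s_T)-z_T|\lesssim K\delta .
\]
Moreover, $z(s)$ is defined within $O(K^{-3})$ of $s_T$, and its derivatives of order $j$ are $O(K^j)$ there.

Differentiating the equations defining $z(s)$ gives
\[
\partial_{dz(\xi)}X(s_i;z)=\xi_i\big(X_{T_i}'(s_i)-X'(s_i;z)\big),\qquad i=0,1 .
\]
At $s_T$, the two velocity differences are $\gtrsim\min(r,1/K)$, by \eqref{r}. Therefore $|dz(\xi)|\gtrsim\delta|\xi|$ at $s_T$.

Cover the points $s_T$ by $O(K^6)$ squares of side $K^{-3}$. On each square, $z(s)$ and $\Psi_t(s):=X(t;z(s))$ differ from Taylor polynomials of degree $O_{A,k}(1)$ by at most $K^{-k}\delta^{10}$ in $C^1$. In view of the lower bound on $dz$, these errors are harmless below. So we may use Lemma \ref{tame} on each square.

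Let $D_T$ be the function $D$ at $z(s_T)$ for an orthonormal basis $\zeta_1,\zeta_2$ of the image of $dz(s_T)$. Put $\kappa_T:=|\det(dv(\zeta_1),dv(\zeta_2))|$. Under (C), let $\eta:=\lambda^{k-1}$. Under (N), pass to a fraction $\glog1$ of $P$ on which $\max(\kappa_T,\delta)\sim\kappa$, and let $\eta:=\kappa\lambda^{k-2}$. Let $\ell\sim\min(1,\delta/\eta)$ be dyadic.

\emph{We claim that, after a negligible deletion from each shading, the members of $P$ shaded at any one cell lie in $\la1$ dyadic cubes of side $\ell$.}

This is trivial if $\eta\lesssim\delta$. Otherwise $\|D_T\|_{k,t}\gtrsim\eta$ for all $t$. On each interval of length $K^{-\alpha/2}$, approximate $D_T$ in $C^k$ to within $K^{-k}\eta$ by a polynomial of degree $O_{A,\alpha,k}(1)$. The interval splits into $O(1)$ pieces, on each of which a fixed derivative of the polynomial, of order at most $k$, has size $\gtrsim\eta$. By the one dimensional sublevel set estimate, the set $\{|D_T|\le K^{-k}\eta\}$ is covered by $O(K^{\alpha/2})$ intervals of length $1/K$. Delete this set from $Y(T)$. By \eqref{ends}, the cost is $O(K^{-\alpha/2}\sigma)$.

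If $T$ is now shaded at $(q,t)$, then $\Psi_t(s_T)$ is within $O(K\delta)$ of $q$, and $|d\Psi_t(\xi)|\gtrsim K^{-k}\eta|dz(\xi)|$ at $s_T$. Lemma \ref{tame}(a) proves the claim.

For a dyadic $\ell$-cube $B$, let $E_B$ be the set of cells shaded by $P\cap B$. By the claim, $\sum_B|E_B|\la|E_r(T_1)|$. It remains to show that $\sigma\#(P\cap B)\la\tau|E_B|$.

Under (C), we have $\ell/\delta\lesssim\lambda^{1-k}$, and Lemma \ref{clean}(b) gives the first bound in the minimum. Since $P$ is a plank,
\[
\#(P\cap B)\la(\ell/\delta)(1+\lambda\ell/\delta)\lesssim\lambda^{3-2k}.
\]
So \eqref{bush}, applied to $P\cap B$, gives the second bound.

Under (N), we have $\kappa\ell/\delta\lesssim\lambda^{2-k}$. By Lemma \ref{tame}(b), a ball of radius $\rho$ with $\delta\le\rho\lesssim\ell$ contains $\la\lambda^{2-k}\rho/\delta$ members of $P$. Two tubes at distance $\sim\rho$ share cells of measure $O(\delta/\rho)$. So the squared multiplicity of $P\cap B$ has integral $\la\lambda^{2-k}\#(P\cap B)$. Cauchy-Schwarz finishes the proof.
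\end{proof}

Sum Lemma \ref{tau} over $T_1$, and use \eqref{H}, Lemma \ref{clean}(c) and $|E|\sim_{\log}\mu\sigma^2/(\delta h)$. The result is
\begin{equation}\label{key}
h^2\la\mu\tau\min(r^{\beta-1},\sigma^{-2}).
\end{equation}

\subsection{Proof of Proposition \ref{inc}: Item (2)}

Take any hairbrush, and recall that $h\gtrsim m^2\sigma/\delta$. Then \eqref{key} gives
\[
m^3\la\delta\lambda^{2-k}\sigma^{-5},
\]
which is the first bound. From \eqref{r} we get $m^2\la\lambda/\sigma$. Multiply the first bound by the $(k-2)$-th power of this inequality and by $m^6\la1$. We obtain $m^{2k+5}\la\delta\sigma^{-k-3}$.

\subsection{Proof of Proposition \ref{inc}: Item (1)}

The sharp exponent needs one more step. We show that either \eqref{done} holds, or the directions can be confined to a strip of width $\la\lambda$.

For each dyadic $r\in[\delta,4]$, choose a maximal family of disjoint $r$-planks $P_i$, each with at least $r/\delta$ tubes. For $T\in P_i$, let $e_r(T)$ be the orientation of $P_i$. For the other tubes it is undefined.

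\begin{lemma}\label{plank}
Let $P$ be an $r$-plank with orientation $e$. Then $P$ contains $\la r/\delta$ tubes for which $e_r(T)$ is undefined or makes an angle at least $K^5\lambda$ with $e$.
\end{lemma}

\begin{proof}
The tubes of the first kind form a plank. By maximality there are fewer than $r/\delta$ of them.

Consider the planks $P_i$ that intersect $P$ and make an angle $\sim\omega\ge K^5\lambda$ with it. Two tubes in $P\cap P_i$ satisfy $\omega d\lesssim K^4(\delta+\lambda d)$. Hence $d\lesssim K^4\delta/\omega$ and $|e^\perp\cdot\Delta v|\lesssim K^4\delta$. Since directions are separated,
\[
\#(P\cap P_i)\la\min(1/\omega,\ r/\delta).
\]
The directions of all the tubes in these $P_i$ lie in one rectangle with sides $O(r)$ and $O(r\omega+K^4\delta)$. The $P_i$ are disjoint and each has at least $r/\delta$ members, so there are $\la1+r\omega/\delta$ of them. Multiply the two bounds and sum over dyadic $\omega$.
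\end{proof}

Call a pair $(T_0,T)$ \underline{aligned} if, for some $r$, the orientation $e_r(T)$ is defined and $v_{T_0}$ is within $K^6\lambda$ of the line
\[
L_r(T):=v_T+\R e_r(T).
\]
Suppose that at least half of the crossings are not aligned, and take a hairbrush among them. For $T\in P(T_1)$, the angle between $e_T$ and $e_{T_1}$ is $O(K^2\lambda)$. So $e_r(T)$ is undefined or makes an angle at least $K^5\lambda$ with $e_{T_1}$. Lemma \ref{plank} gives $\#P(T_1)\la r/\delta$, and \eqref{H} then gives \eqref{done}.

Suppose instead that at least half of the crossings are aligned. For some fixed $r$, there is a set of cells of measure $\glog|E|$, at each of which $\glog\mu^2$ pairs are aligned through this $r$. At such a cell, Cauchy-Schwarz gives $\glog\mu^3$ triples $(T_0,T_0',T)$ for which $v_{T_0}$ and $v_{T_0'}$ are both within $K^6\lambda$ of $L_r(T)$. By (R2), most of these triples have $|v_{T_0}-v_{T_0'}|\ge1/K$. Hence $\glog\mu$ of the tubes at the cell have lines $L_r(T)$ within $O(K^7\lambda)$ of one line, in the space of lines that meet the unit square.

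Sort the tubes into classes by a grid of mesh $K^7\lambda$ in this space of lines. Each class has $\la\lambda\delta^{-2}$ tubes, because its directions lie in a strip. At each of the cells above, keep only the most popular class, and discard all other cells. The remaining shading has total measure $\glog\sigma M$. So one of the classes is a regular configuration with the same $\mu$ and $\sigma$. We pass to that class, and thus assume
\[
M\la\lambda\delta^{-2},\qquad h\ga\frac{m^2\sigma}{\lambda\delta}.
\]

Take a hairbrush in this configuration, with its scale $r$ from \eqref{H}. From \eqref{bush} and \eqref{r} we get
\begin{equation}\label{easy}
m\la\lambda^{1/2},\qquad m\la\lambda\sigma^{-1/2}.
\end{equation}
Insert $\beta=3/4$ and $r\ga h\delta/\lambda$ into \eqref{key}. This gives $h^{9/4}\la\mu\tau(\lambda/\delta)^{1/4}$, and therefore
\begin{equation}\label{last}
m^{7/2}\la\delta\lambda^{5/2}\sigma^{-9/4}\tau .
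\end{equation}

If $\sigma^{-1}\le\lambda^{2-k}$, then $\tau\lesssim\lambda^{2-k}$. Multiply \eqref{last} by the power $k-9/2$ of the second bound in \eqref{easy}. We obtain $m^{k-1}\la\delta\sigma^{-k/2}$.

Otherwise $\tau\lesssim\min(\sigma^{-1},\lambda^{3/2-k})$. Use the first bound in \eqref{easy} in the same way. With $b:=\min(1,(2k-9)/4)$, we obtain
\[
m^{k-1}\la\delta\lambda^{(2k+1)/4}\sigma^{-9/4}\tau\lesssim\delta\,\sigma^{-9/4-b}\,\lambda^{(2k+1)/4-(k-3/2)(1-b)} .
\]
The exponent of $\lambda$ is $1/8$ for $k=5$, $17/8$ for $k=6$, and $(2k+1)/4$ for $k\ge7$. Also $9/4+b\le k/2$. This completes the proof of Proposition \ref{inc}.

\section{Proof of Theorem \ref{main}: Items (1) and (3)}

\subsection{The oscillatory integral estimates}

We follow the scheme of \cite{WW24}. Put $l=k$ for Item (1) and $l=2k+6$ for Item (3). By Subsection \ref{model} and Proposition \ref{inc}, on every small cube we have
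\begin{equation}\label{mustar}
\mu\la\mu_*:=\delta^{-\frac{l-2}{l-1}}\sigma^{-\frac l{2(l-1)}} .
\end{equation}
By interpolation with the trivial $L^\infty$ bound, it suffices to treat
\[
p=p_l=2+2\vartheta,\qquad \vartheta:=\frac{2(l-1)}{3l-2}.
\]
This value of $\vartheta$ satisfies
\begin{equation}\label{num}
\sigma^{1-\vartheta}(\mu_*\delta^4)^\vartheta=\delta^2 .
\end{equation}

Fix a small $\varepsilon>0$. Let $K\sim N^\varepsilon$ be dyadic, $\alpha=\varepsilon$ and $A=2/\varepsilon$. For a dyadic $\lambda$, choose a dyadic $\delta\sim(\lambda N)^{-1/2}$ and define
\[
\|f\|_{p,\delta}^p:=\sum_\theta\delta^2\Big(\delta^{-2}\int_\theta|f|^2\Big)^{p/2},
\]
where $\theta$ runs over dyadic $\delta$-squares. This norm is non-increasing in $\delta$ and is at most $\|f\|_p$. Let $S(\lambda)$ be the best constant in
\[
N^3\int_Q|\mathcal T_Nf|^p\le S(\lambda)\|f\|_{p,\delta}^p
\]
over all $f$ and all cubes $Q$ of side $\lambda$. Trivially $S(\lambda)\lesssim K^{30}$ if $1\le\lambda N\le K^{10}$. We shall prove that
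\begin{equation}\label{rec}
S(\lambda)\llog K^\alpha S(\lambda/K)+K^{C}\qquad(K^{10}/N<\lambda\le1/K),
\end{equation}
with $C$ depending only on $k$. Iterating $O(1/\varepsilon)$ times gives $S(1/K)\lesssim N^{O(\varepsilon)}$. Summing over $O(K^3)$ cubes then proves \eqref{goal}.

\emph{Wave packets.} Rescale $Q$ to unit size, and call the resulting operator $\mathcal S$. It has frequency $\lambda N\sim\delta^{-2}$, and we must bound $\delta^{-6}\int|\mathcal Sf|^p$ over the unit cube. Let $\bx_0$ be the center of $Q$. Apply a partition of unity at scale $\delta$ and Fourier series to $e^{iN\phi(\bx_0;\cdot)}f$. This gives the usual decomposition $f=\sum_Tf_T$. Each $f_T$ is a coefficient $c_T$ times a modulated bump function on $3\theta$, where $\theta=\theta(T)$, and
\[
\sum_{\theta(T)=\theta}|c_T|^2\lesssim\delta^{-2}\int_{3\theta}|f|^2 .
\]
The $f_T$ are almost orthogonal. We have $|\mathcal Sf_T|\lesssim|c_T|\delta^2$, and $\mathcal Sf_T$ decays rapidly in $N$ outside the $K\delta$-neighborhood $T$ of a rescaled characteristic curve with $y\in\theta$.

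We quote two estimates, both up to rapidly decaying errors. The first is H\"ormander's fixed-time bound \cite{Hor73},
\[
\int|\mathcal Sg(x,t)|^2dx\lesssim\delta^4\|g\|_2^2 .
\]
The second is the refined decoupling theorem for elliptic phases, due to Iosevich, Liu and Xi \cite[Theorem 5.1]{ILX22}; see \cite[Subsection 3.3]{BHR26} for its formulation on subcubes. Let $\mathbb W$ be a set of wave packets, and let $U$ be a union of $\delta$-cubes, each meeting at most $L$ of their tubes. Then, for every $\varepsilon'>0$ and uniformly in $Q$,
\begin{equation}\label{dec}
\int_U\Big|\sum_{T\in\mathbb W}\mathcal Sf_T\Big|^4\lesssim_{\varepsilon'}\delta^{-\varepsilon'}L\sum_{T\in\mathbb W}\|\mathcal Sf_T\|_4^4 ,
\end{equation}
where the norms on the right carry a weight adapted to the unit cube.

\emph{Pigeonholing.} Normalize $\|f\|_{p,\delta}=1$. Discard the packets that miss the cube and those with $|c_T|\le N^{-100}$. At a logarithmic cost, we may assume that $|c_T|\sim c$ for all $T$, and that each square $\theta$ in use has $\sim\nu$ packets. If there are $M$ packets in all, then
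\begin{equation}\label{norm}
c^p\delta^2M\nu^\vartheta\lesssim1 .
\end{equation}

Tile the unit cube by cubes $q$ of side $K\delta$. Choose a collection $\mathcal Q$ of them on which the integrals $\int_q|\mathcal Sf|^p$ are comparable and which carries a fraction $\glog1$ of the whole integral. Let $Q'$ run over the subcubes of side $1/K$. Say that $(T,Q')$ has type $(i,j)$ if $T$ meets between $2^i$ and $2^{i+1}-1$ cubes of $\mathcal Q$ inside $Q'$, and the number of subcubes with this property for $T$ is between $2^j$ and $2^{j+1}-1$.

For a given type, let $f_{Q'}$ be the sum of those $f_T$ for which $(T,Q')$ has that type. There are $O(\log^2N)$ types. So for some type there is $\mathcal Q'\subset\mathcal Q$ with $\#\mathcal Q'\glog\#\mathcal Q$ and
\[
\int_q|\mathcal Sf|^p\llog\int_q|\mathcal Sf_{Q'}|^p\qquad(q\in\mathcal Q',\ q\subset Q').
\]

\emph{The case $2^j\le K^\alpha$.} Each packet occurs in $O(K^\alpha)$ of the functions $f_{Q'}$. By \eqref{norm},
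\[
\sum_{Q'}\|f_{Q'}\|_{p,\delta}^p\lesssim K^\alpha .
\]
Applying the definition of $S(\lambda/K)$ on each $Q'$ gives the first term in \eqref{rec}.

\emph{The case $2^j>K^\alpha$.} For each tube that occurs with this type, let $Y(T)$ be the union of the time intervals of the $\sim2^{i+j}$ cubes counted above. Then $|Y(T)|\sim\sigma:=\min(1,2^{i+j}K\delta)$. During a time interval of length $1/K$, a tube meets $O(1)$ subcubes, so \eqref{ends} holds.

Split the tubes into $O(K^2\nu)$ families with $K\delta$-separated directions, and apply \eqref{mustar} to each family at scale $K\delta$. The number of pairs $(T,q)$ counted above is then $\la\nu\mu_*\#\mathcal Q$. Hence half of the cubes $q\in\mathcal Q'$ meet $\la\nu\mu_*$ tubes of the corresponding $f_{Q'}$. Let $U$ be their union. It still carries a fraction $\glog1$ of the integral.

By \eqref{dec},
\[
\int_{U\cap Q'}|\mathcal Sf_{Q'}|^4\la\nu\mu_*Mc^4\delta^{10}.
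\]
At time $t$, only the tubes with $t\in Y(T)$ contribute on $U\cap Q'$. So H\"ormander's bound gives
\[
\int_{U\cap Q'}|\mathcal Sf_{Q'}|^2\lesssim\sigma Mc^2\delta^6 .
\]
By H\"older's inequality, \eqref{num} and \eqref{norm},
\[
\int_{U\cap Q'}|\mathcal Sf_{Q'}|^p\la c^pM\nu^\vartheta\delta^8\lesssim\delta^6 .
\]
Summing over the $K^3$ subcubes gives the second term in \eqref{rec}.

\subsection{The dimension of Kakeya sets}

Fix a small constant $\lambda$. Given a $\phi$-Kakeya set, there is a set of directions of positive outer measure whose curves belong to one model family. Cover the rescaled Kakeya set by small balls with dyadic radii, and let $n_j$ be the number of balls of radius $2^{-j}$.

By pigeonholing, for some large $j$ there is a set of directions of outer measure $\gtrsim j^{-2}$ whose curves spend time $\gtrsim j^{-2}$ in the balls of radius $\delta=2^{-j}$. Choose $M\gtrsim j^{-2}\delta^{-2}$ of these curves with $\delta$-separated directions, and give each a shading of measure $\sigma\sim j^{-2}$ inside these balls. Condition \eqref{ends} holds with $K=\delta^{-\varepsilon}$ and $\alpha=1/2$, and $|E|\lesssim\delta n_j$.

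The first bound of Proposition \ref{inc}(2) gives $\mu\lesssim\delta^{-2/3-C\varepsilon}$. Hence $n_j\gtrsim\delta^{-7/3+C'\varepsilon}$. As the cover and $\varepsilon$ were arbitrary, the Hausdorff dimension is at least $7/3$.

\section{Proof of Theorem \ref{main}: Item (2)}

Near the origin, consider the analytic metric
\[
dt^2+\langle A(t)^{-1}dx,dx\rangle,\qquad A(t):=\begin{bmatrix}1&t^{k-1}\\t^{k-1}&1+t^2\end{bmatrix}.
\]
Along a unit speed geodesic the momentum $\xi$ dual to $x$ is constant, and
\[
\frac{dx}{dt}=\frac{A(t)\xi}{\sqrt{1-\langle A(t)\xi,\xi\rangle}} .
\]
The $t$-axis is a geodesic. Its variations are $b_0+B(t)b_1$, where $B(t)=\int_0^tA$ and $b_0,b_1\in\R^2$. So the functions $D$ have the same span as
\[
1,\qquad t,\qquad t+t^3/3,\qquad t^k/k,\qquad \det B=t^2+O(t^4).
\]
For $k\ge4$, their $k$-jets are linearly independent. By Lemma \ref{jets}, $\rank\fW_k=4$.

The geodesics with $\xi_2=0$ include the curves
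\[
X_{u,v}(t)=(u+vt,\ vt^k/k),\qquad u,v\in\R .
\]
Their parameters $y_{u,v}=X_{u,v}(\epsilon)$ depend linearly and invertibly on $(u,v)$. For small $\lambda$, set
\[
\delta:=\lambda^{k-1},\qquad N:=\lambda^{-1}\delta^{-2}.
\]
Let $c>0$ be a small constant, and let $(u,v)$ run over the $\sim\lambda\delta^{-2}$ points of $\delta\mathbb Z^2$ with $|u|\le\lambda$ and $|v|\le c$. Define
\[
f_{u,v}(y):=e^{-iN\phi((u,0,0);y)}\mathbf 1_{|y-y_{u,v}|\le c\delta}.
\]
These functions have disjoint supports, of total measure $\sim\lambda$.

Suppose that $|t|\le\lambda$ and $|x-X_{u,v}(t)|\le\lambda\delta$. The function $y\mapsto\phi(\bx;y)-\phi((u,0,0);y)$ has gradient $O(\lambda\delta)$ at $y_{u,v}$, by \eqref{char}, and its Hessian is $O(\lambda)$. So the phase in $\mathcal T_Nf_{u,v}(\bx)$ varies by $O(c)$, and $|\mathcal T_Nf_{u,v}|\gtrsim\delta^2$ on a tube of volume $\sim\lambda^3\delta^2$.

All these tubes lie in one box with sides $O(\lambda)$, $O(\lambda\delta)$, $O(\lambda)$. The average of $\sum|\mathcal T_Nf_{u,v}|^2$ over this box is therefore $\gtrsim\lambda\delta^3$. Assume that \eqref{goal} holds for some $p\ge2$, and apply it to $\sum\pm f_{u,v}$ with random signs. The inequalities of Khintchine and H\"older give
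\[
(\lambda\delta^3)^{p/2}\,\lambda^3\delta\lesssim N^{-3+p\varepsilon}\lambda=N^{p\varepsilon}\lambda^4\delta^6 .
\]
Letting $\lambda\to0$ and then $\varepsilon\to0$, we find $(3k-2)p/2\ge5k-4$, that is, $p\ge p_k$. An estimate with $p<2$ would imply one with $p=2$ by interpolation with $L^\infty$. This proves Item (2).

\end{document}
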